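# Spherical classes in $QX$ and multiple points of immersions: the conjectures of Eccles and Hưng

Claude

*Autonomous unpublished manuscript*

**Abstract.** We restrict the leading term of a spherical class in $H_*(QX;\mathbb F_2)$ for an arbitrary connected space $X$ of finite type. This proves Eccles's conjecture in all odd degrees, for all suspensions, and for $\mathbb RP^\infty$. We show that the conjecture is false for $BSO(3)$ in degree 8. We also compute the Lannes–Zarati homomorphism of every unstable module in homological degrees $s\ge3$. This proves Hưng's algebraic conjecture on spherical classes and disproves its proposed extension to all unstable modules. As an application we obtain vanishing theorems for the multiple-point manifolds of immersions of any codimension.

## 1. Introduction

Szűcs [Sz] computes cobordism groups of Morin maps from facts about immersions, notably the possible numbers of multiple points in codimension two. This is one case of a general question: which characteristic numbers can the multiple-point manifolds of an immersion have? Modulo 2, it is a question about a Hurewicz map.

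Coefficients are $\mathbb F=\mathbb F_2$ unless stated otherwise, and $A$ is the Steenrod algebra. Let $X$ be a connected pointed CW complex of finite type. Put $QX=\Omega^\infty\Sigma^\infty X$ and $D_rX=(X^{\wedge r})_{h\Sigma_r}$. The Hurewicz map is
$$h=\sum_r h_r:\ \pi_n^sX\longrightarrow \tilde H_nQX=\bigoplus_{r\ge1}\tilde H_nD_rX .$$
The *leading weight* of $f$ is the least $r$ with $h_r(f)\neq0$.

If $X=MO(k)$, then $f$ is the cobordism class of a self-transverse immersion $M^{n-k}\looparrowright\mathbb R^n$. The class $h_r(f)$ records the mod 2 characteristic numbers of its $r$-fold point manifold $L_r$, with normal structure group $O(k)\wr\Sigma_r$ [KS, AE].

The algebraic counterpart of $h$ is the Lannes–Zarati homomorphism [LZ] of an unstable module $N$. We use its dual
$$\ell_s:R_sN\to \operatorname{Tor}_s^A(\mathbb F,N).$$
Here $R_sN$ is spanned by elements $\omega P_sx$, where $x\in N$ and $\omega$ lies in the Dickson algebra $\mathcal D_s$ (see §2).

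The following conjectures have been made.

* **(E)** (Eccles; see [Z].) If $h(f)\ne0$, then the stable map $f$ is detected by mod 2 homology or by a primary operation in its mapping cone.
* **(H)** (Hưng [H1].) For $N=\mathbb F$ and $s\geq 3$, the map $\ell_s$ vanishes in positive degrees.
* **(H′)** [HT, Conjecture 1.2]. The same holds for every unstable $N$.
* **(G)** [HT, Conjecture 1.1]. The map $h$ vanishes on elements of Adams filtration at least 3.

**Previous results.** Curtis's conjecture, the analogue of (E) for $S^0$, was proved by OpenAI in September 2026 [O]. It gives (E) when $X$ is a sphere. Conjecture (H) was known for $s=3,4,5$ [H1, H3, HQT] and on decomposable classes [HPe]. Hưng–Nam [HN] and Hưng–Powell [HP] proved weak forms of (H) and (H′), in which $\ell_s$ is composed with the dual of Singer's transfer. Kuhn [K3] proved that Adams filtration at least $s$ forces $h_r(f)=0$ for $r<2^s$, as announced by Lannes and Zarati.

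**New results.**

**Theorem A.** *Let $f\in\pi_n^sX$ have $h(f)\neq 0$ and leading weight $r>2$. Then $n$ is even, and either*

1. *$r=4$ and $h_4(f)$ is a square, or*
2. *$r=2^s\ge8$ and $h_r(f)=\xi^r$ for some $\xi\in\tilde H_*X$.*

*Neither case occurs if all cup squares in $\tilde H^*X$ vanish, or if $X=\mathbb RP^\infty$. Case 2 does not occur if $f$ has finite order and every square in $\tilde H^*X$ lifts to an integral class.*

*Consequently (E) holds for every $X$ in odd degrees. It holds in all degrees for every suspension and for $\mathbb RP^\infty$.*

**Theorem B.** *Conjecture (E) is false. For $X=BSO(3)$ and for $X=MO(2)$, there is an $f\in\pi_8^sX$ of Adams filtration at least 2 with $h_4(f)\ne0$.*

**Theorem C.** *Let $N$ be unstable, $x\in N$ and $s\ge3$. In the notation of the bar complex,*
$$\ell_s(\omega P_sx)=0\quad(\omega\in\mathcal D_s,\ |\omega|>0),\qquad \ell_s(P_sx)=[Sq^1|\cdots|Sq^1]\,x^{2^s},$$
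*where $x^2$ means $Sq^{|x|}x$. In particular (H) is true. Conjecture (H′) fails for $s=3$ and the module with basis $x,x^2,x^4,x^8$, where $|x|=1$.*

**Corollary D.** *Suppose the mod 2 characteristic numbers of $L_1=M$ and $L_2$ vanish for an immersion $M^{n-k}\looparrowright \mathbb R^n$. Then those of every $L_r$ vanish under any one of the following hypotheses:*

* *$n$ is odd;*
* *$k=1$;*
* *the normal bundle has a nowhere-zero section;*
* *the numbers of $L_4$ vanish and the immersion has finite order in the cobordism group.*

*On the other hand, there is an immersion $M^6\looparrowright\mathbb R^8$ with an odd number of quadruple points for which the numbers of $L_1,L_2,L_3$ all vanish.*

The corollary follows by applying Theorems A and B to $MO(k)$ and $\Sigma MO(k-1)$. Here $MO(1)\simeq\mathbb RP^\infty$, the map $\Sigma MO(k-1)\to MO(k)$ is injective in homology, and squares in $\tilde H^*MO(k)$ lift to integral classes by complexification.

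By Kuhn's theorem, (G) can fail for our spaces $X$ only through case 2 of Theorem A. I do not know whether that case occurs, so (G) is not settled in full.

**Method.** The vanishing results reduce to two statements about extensions of modules, Propositions 4 and 6. Lemma 3 is a rank-two relative of the decomposability theorems of [HN, HP]. Its proof uses Kameko's halving map [Ka]. Halving, and the use of integral classes to exclude fourth powers, also appear in [O]. No result of [O] is used.

## 2. The Singer construction

Modules are nonnegatively graded and of finite type. Theorem C reduces to this case by naturality. We write $\operatorname{Tor}_s(M)=\operatorname{Tor}^A_s(\mathbb F,M)$. A *functional* is a linear form on one degree of a module, extended by zero. It is *invariant* if it kills the image of every $Sq^r$ with $r>0$.

The facts recalled in this section are standard [S, LZ, HP].

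For any $A$-module $M$, the module $RM$ is the free $\mathbb F[u]$-module on classes $Px$ of degree $2|x|$, additive in $x$, with
$$Sq^r(u^kPx)=\sum_j\binom{|x|+k-j}{r-2j}u^{k+r-2j}PSq^jx. \tag{1}$$
The functor $R$ is exact, and $\Sigma^au^aRM=R\Sigma^aM$.

If $M$ is unstable, then $RM$ embeds in $\mathbb F[u]\otimes M$ by $Px=\sum_i u^{|x|-i}\otimes Sq^ix$. In that case
$$(Px)^2=P(x^2),\qquad (u^kPx)^2=Sq^1\big(u^{2k-1}P(x^2)\big)\quad(k\ge1).\tag{2}$$

Let $N$ be unstable. Iteration gives $R^sN\subset\mathbb F[t_1,\dots,t_s]\otimes N$, where $t_1$ is the outermost variable. Put
$$U_i=\langle t_1,\dots,t_i\rangle,\qquad V_i=\prod_{a\in U_{i-1}}(t_i+a),\qquad P_s=P\circ\cdots\circ P.$$
The classes $P_sx$ are $GL_s$-invariant. As $x$ runs through a basis, they are independent over the polynomial ring. We have
$$R^sN=\mathbb F[V_1,\dots,V_s]\,P_sN,\qquad R_sN=\mathcal D_s\,P_sN,\qquad \mathcal D_s=\mathbb F[t_1,\dots,t_s]^{GL_s}.$$
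Let $B$ be the stabilizer of the flag $(U_i)$. It has odd index in $GL_s$, so summation over $GL_s/B$ is an $A$-linear retraction $\operatorname{Tr}:R^sN\to R_sN$.

In rank two we call the variables $t,u$ and put
$$\bar u=u(u+t),\qquad d_0=t\bar u,\qquad d_1=t^2+\bar u.$$
Then $P(u^kPx)=\bar u^kP_2x$ and $\mathcal D_2=\mathbb F[d_0,d_1]$. Applying (1) twice gives the total square
$$Sq(P_2x)=\sum_j(1+d_1+d_0)^{|x|-j}P_2Sq^jx.\tag{3}$$
In particular $Sq^1P_2x=0$ and $Sq^2P_2x=|x|\,d_1P_2x$. We also have
$$\operatorname{Tr}(tR^2N)\subset d_0R_2N\subset R(uRN).\tag{4}$$
For the first inclusion, set $t=0$ in the three-term sum of polynomial coefficients. One term vanishes and the other two cancel. An invariant divisible by $t$ is divisible by $d_0$.

## 3. Extensions

An *extension of $M$ in dimension $D$* is an exact sequence of $A$-modules
$$0\to\mathbb Fe\to E\to M\to0,\qquad |e|=D+1.$$
Such extensions are classified by the linear forms on $\operatorname{Tor}_1(M)$ in degree $D+1$. When $M$ is unstable, define a functional $Y_E$ of degree $D$ on $RM$ by the following equation in $E$:
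$$Sq^{|w|+k+1}w=Y_E(t^kPw)\,e .$$

Let $\operatorname{Res}:\mathbb F[t^{\pm1}]\otimes M\to M$ take the coefficient of $t^{-1}$. It commutes with Steenrod operations. For unstable $N$, consider the $A$-submodules
$$Z_0(N)=\mathbb F[t,u]\,P_2N,\qquad Z(N)=t^{-1}Z_0(N)$$
of $\mathbb F[t^{\pm1}]\otimes RN$. They satisfy
$$\operatorname{Res}Z_0(N)=0,\qquad \operatorname{Res}(t^{-1}u^jP_2x)=u^jP(x^2).\tag{5}$$

The plan is to extend $Y_E$ to $Z(N)$, where the relevant elements become decomposable.

**Lemma 1.** *(a) The functional $Y_E$ is invariant.*

*(b) Let $N$ be unstable and zero below degree $n$. Let $(M,Z)$ be $(RN,Z(N))$ or $(uRN,uZ(N))$. Let $E$ be an extension of $M$ in dimension $D=2m$, and suppose that $[m+1,2m-2n]$ contains no power of 2. Then, in degrees at most $D$, the map $\operatorname{Res}:Z\to M$ lifts to a map $\pi:Z\to E$ that commutes with Steenrod operations and equals $Y_E\,e$ on $RM$.*

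*Proof.* Truncate $M$ and $E$ above degree $D+1$. For $w$ in either module and $a\in\mathbb Z$, put $\langle a,w\rangle=\sum_i t^{a-1-i}\otimes Sq^iw$. Then $\operatorname{Res}\langle a,w\rangle=Sq^aw$, and Singer's form of the Adem relations is
$$Sq^r\langle a,w\rangle=\sum_{2j\le r}\binom{a-1-j}{r-2j}\langle a+r-j,Sq^jw\rangle .$$
Each homogeneous $\zeta\in\mathbb F[t^{\pm1}]\otimes M$ is uniquely a sum $\sum_a\langle a,w_a\rangle$. Choose a linear section $w\mapsto\tilde w$ of $E\to M$. Put $\tilde\zeta=\sum\langle a,\tilde w_a\rangle$ and $\pi(\zeta)=\operatorname{Res}\tilde\zeta$. This lifts $\operatorname{Res}$ and equals $Y_E\,e$ on $RM$.

Since $E=M$ in degrees at most $D$, we need only check $\pi Sq^r\zeta=Sq^r\pi\zeta$ for $|\zeta|=D-r$. By the displayed formula, $Sq^r\tilde\zeta=\widetilde{Sq^r\zeta}$ unless some nonzero $w_a$ satisfies
$$D+1-r/2\le|w_a|\le D.\tag{6}$$

If $\zeta=t^kPw$ with $k\ge-1$, the only coefficient is $w$. It has $|w|+r/2\le(D+1)/2$, so (6) fails. This proves (a).

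The ring $\mathbb F[t,u]$ is free over $\mathbb F[t,\bar u]$ on $1,u$. So in (b) it remains to treat $\zeta=t^kuPw$ with $k\geq-1$ and $w\in RN$. The telescoping series $u=\sum_{p\ge0}t^{1-2^{p+1}}\bar u^{2^p}$ shows that the coefficients of $\zeta$ are the elements $u^{2^p}w$. Here $|w|+r/2\le m$ and $|w|\ge2n$. Thus (6) would give $m+1\le2^p\le2m-2n$. ∎

The numerical hypothesis holds automatically at a leading term.

**Lemma 2.** *Suppose $N^0=0$, and let $y$ be a nonzero invariant functional of degree $m$ on $RN$. Choose $x$ of maximal degree $n$ such that $y(u^\kappa Px)\ne0$, where $\kappa=m-2n$. Then $[m+1,2m-2n]$ contains no power of 2.*

*Proof.* Write $n+\kappa+1=2^lq$ with $q$ odd. Suppose $\kappa\ge2^l$. Then $q\ge3$, and (1) gives
$$Sq^{2^l}(u^{\kappa-2^l}Px)=u^\kappa Px+\big(\text{terms }u^iPx'\text{ with }|x'|>n\big).$$
This contradicts invariance, so $\kappa<2^l$.

The interval is $[2^{l+1}q-\kappa-1,\ 2^{l+1}q-2]$, which lies in $[2^l(2q-1),\,2^{l}\cdot 2q)$. A power of 2 in it must equal $2^l(2q-1)$. This forces $q=1$ and $\kappa=2^l-1$, hence $n=0$. ∎

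**Lemma 3.** *Let $N$ be unstable and $x\in N$.*

*(a) Every invariant functional $\lambda$ on $Z(N)$ kills $d_1^\kappa P_2x$.*

*(b) Let $\kappa$ be odd. Let $\lambda$ be an invariant functional on $uZ(N)$ that kills $t^{4k}\bar uP_2z$ for all $k\geq0$ and all $z$ of odd degree. Then $\lambda$ kills $\bar ud_1^{\kappa-1}P_2x$.*

*Both statements hold with $Z_0$ in place of $Z$, unless $\kappa+1$ is a power of 2 dividing $|x|$.*

*Proof.* Call $t^iu^jP_2z$ an *even monomial* if $i$ and $j$ are even. In each of the four modules, every even monomial is a $Sq^1$-boundary, except possibly $P_2z\in Z_0(N)$. This proves (a) for even $\kappa$.

For odd $\kappa$, (a) follows from (b). Indeed, modulo even monomials, we have $d_1^\kappa P_2x\equiv\bar ud_1^{\kappa-1}P_2x$, and $t^{4k}\bar uP_2z\equiv Sq^2(t^{4k}P_2z)$ for $|z|$ odd. By induction it therefore suffices to deduce (b) for $\kappa$ from (a) for $(\kappa-1)/2$.

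We may assume that $\lambda$ has degree $4|x|+2\kappa\equiv2\pmod4$. We first show that $\lambda(t^iu^jP_2z)=0$ whenever $|z|$ is odd. We may take $i,j$ odd and $i+j\equiv2\pmod 4$. Work modulo even monomials.

* If $j=1$, then $i=4k+1$, and the hypothesis applies.
* If $i\ge1$ and $j\ge3$, the element is $Sq^2(t^{i-1}u^{j-1}P_2z)$.
* If $i=-1$, then $j\equiv3\pmod 4$, and the element is $Sq^2(t^{-1}u^{j-2}P_2z)$.

Let $K\subset N$ consist of those $z$ for which $\lambda$ kills every $t^iu^jP_2z$ in its domain. By (3),
$$Sq^{4k}(\varphi P_2z)=\varphi P_2Sq^kz+\sum_{i<k}\varphi_iP_2Sq^iz$$
for suitable coefficients $\varphi_i$. Induction on $k$ shows that $K$ is a submodule. It contains all elements of odd degree. Halving the degrees in $N/K$, and renaming $Sq^{2k}$ as $Sq^k$, therefore gives an unstable module $N_1$.

Define a surjection $C:uZ(N)\to Z(N_1)$, or $C:uZ_0(N)\to Z_0(N_1)$, by
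$$C(t^{2i+1}u^{2j+1}P_2z)=t^iu^jP_2\bar z,$$
with $C=0$ on the other monomials. Formula (3) and the identity $Sq(tu)=tu(1+t)(1+u)$ give $CSq^{2r}=Sq^rC$. We have shown that $\lambda=\lambda_1C$ for some functional $\lambda_1$, which is then invariant. Finally,
$$C(\bar ud_1^{\kappa-1}P_2x)=d_1^{(\kappa-1)/2}P_2\bar x ,$$
where $\bar x$ is zero or has degree $|x|/2$. Apply (a) to $\lambda_1$. ∎

**Proposition 4.** *Let $N$ be unstable and let $E$ be an extension of $uRN$. Then $Y_E(d_0R_2N)=0$.*

*Proof.* Suppose not, and choose $a\ge1$ maximal with $Y_E(d_0^aR_2N)\ne0$. Restrict $E$ to $u^aRN$ and suspend $a$ times. This gives an extension $E'$ of $RN'$, where $N'=\Sigma^aN$. Its functional $Y=Y_{E'}$ is nonzero on $R_2N'$ and zero on $d_0R_2N'$. In particular, $Y$ has even degree $2m$.

By Lemma 1(a) and a comparison of (1) with (3), the rule $y(u^\kappa Px)=Y(d_1^\kappa P_2x)$ defines a nonzero invariant functional on $RN'$. Choose $x$ as in Lemma 2, and restrict $E'$ to $R(Ax)$. Lemma 1(b) gives a map $\pi$ on $Z(Ax)$.

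Squares vanish in the suspension $N'$, so $\operatorname{Res}=0$ by (5). Hence $\pi$ is an invariant functional with values in $\mathbb Fe$. It is nonzero on $d_1^\kappa P_2x$, contrary to Lemma 3(a). ∎

When squares do not vanish, the residue contributes. The next lemma controls that contribution.

Let $I\subset A$ be the two-sided ideal generated by $Sq^1$. It is also the left ideal generated by the Milnor primitives $Q_i$, and $A/I$ is $A$ with degrees doubled. So $\operatorname{Tor}_1(A/I)=\mathbb F\otimes_AI$ is concentrated in degrees $2^{i+1}-1$. Each of its elements is represented by a cycle of the form $[Sq^1]z$.

**Lemma 5.** *If $n$ is odd, then $\operatorname{Tor}_1(R\Sigma^nA)$ vanishes in degrees $d\equiv3\pmod4$.*

*Proof.* Let $\iota$ generate $\Sigma^nA$, and put $M_k=u^kR\Sigma^nA$. Then $M_k/M_{k+1}=\Sigma^{k+2n}A/I$. We show by descending induction on $k$ that every $c\in\operatorname{Tor}_1(M_k)$ of degree $d$ maps to zero in $\operatorname{Tor}_1(M_0)$.

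We may assume that $c$ has nonzero image in $\operatorname{Tor}_1(M_k/M_{k+1})$. Then $d=k+2n+2^{i+1}-1$ for some $i$, so $k$ is even. The image is $[Sq^1]u^kPz$ with $|z|=n+2^i-1$.

If $i=0$, the only nonzero chain of degree $d$ for $M_k$ is $[Sq^1]u^kP\iota$. It is not a cycle, because $n+k$ is odd.

So $i\ge1$. Then $k\equiv2\pmod4$ and $|z|$ is even, whence $u^kPz=Sq^1(u^{k-1}Pz)$. Thus $[Sq^1]u^kPz$ is a cycle for $M_k$ that bounds for $M_0$. Subtracting it from $c$ leaves a class coming from $M_{k+1}$. ∎

**Proposition 6.** *Let $L,J$ be submodules of an unstable module $N$, with $L^0=0$ and $x^2\in Sq^1J$ for all $x\in L$. Let $m$ be odd, let $y$ be an invariant functional of degree $m$ on $RN$, and let $E$ be an extension of $uRN$ in dimension $2m$. Assume:*

1. *$Y_E(Pw)=y(w)$ and $Y_E(t^kPw)=0$ for all $w\in uRN$ and $k>0$;*
2. *the restriction of $E$ to $uRJ$ comes from an extension of $RJ$.*

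*Then $y(RL)=0$.*

*Proof.* Suppose not, and choose $x\in L$ of degree $n\geq 1$ by Lemma 2. Then $\kappa=m-2n$ is odd. Pull everything back along $F(n)\to N$, $\iota\mapsto x$, where $F(n)$ is the free unstable module.

Lemma 1(b) gives $\pi$ on $uZ(F(n))$. By assumption 1,
$$\pi(\bar ud_1^{\kappa-1}P_2\iota)=e.$$
Also $\pi$ kills $t^{4k}\bar uP_2z$ for $|z|$ odd. For $k=0$, this holds because $uPz=Sq^1Pz$.

On $uZ_0(F(n))$ the map $\pi$ is an invariant functional. The $Z_0$ version of Lemma 3(b) shows that $\kappa+1$ divides $n$. In particular $\kappa<n$.

By (5), $\operatorname{Res}$ takes values in $uRS$, where $S=A\iota^2$ is the submodule of squares in $F(n)$. We claim that $\operatorname{Tor}_1(RS)\to\operatorname{Tor}_1(RJ)$ is zero in degree $2m+1$.

The map $\Sigma^{2n}A/I\to S$ is an isomorphism through degree $4n+1$. After applying $R$, it is an isomorphism through degree $8n+3$, which exceeds $2m+1$. By (1), the module $R\Sigma^{2n}I$ is generated by the classes $u^kP(Q_i)$. Those with $k$ odd are $Sq^1$-boundaries, so $\operatorname{Tor}_0(R\Sigma^{2n}I)$ vanishes in odd degrees. It follows that
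$$\operatorname{Tor}_1(R\Sigma^{2n}A)\to\operatorname{Tor}_1(RS)$$
is onto in degree $2m+1$. Since $x^2\in Sq^1J$, the composite $\Sigma^{2n}A\to S\to J$ factors through $\Sigma^{2n-1}A$. The claim now follows from Lemma 5.

By assumption 2, the pulled-back extension has an $A$-linear section $\rho$ over $uRS$. Then $\pi-\rho\operatorname{Res}$ is an invariant functional on $uZ(F(n))$. It agrees with $\pi$ on $uZ_0(F(n))$, contradicting Lemma 3(b). ∎

## 4. From rank two to rank $s$

Let $s\ge2$ and $N'=R^{s-2}N$, so that $R^sN=R^2N'$. We write $v$ for the outer variable of whichever inner copy of $R$ is under discussion. Consider the following conditions on a functional $Y$ on $R^sN$.

* **(α)** $Y(d_0R_2N')=0$.
* **(β)** $Y(P(u^\kappa Px))=0$ for $\kappa$ odd and $x\in vN'$. (Here $s\ge3$.)
* **(γ)** $Y(P_i(v^kPx))=0$ for $i,k\ge1$ and $x\in R^{s-i-1}N$, provided that $i\ge2$ or $k$ is even.

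**Lemma 7.** *Suppose $Y=Y\circ\operatorname{Tr}$. Then (α) implies $Y(tR^2N')=0$. If $s\ge3$ and all three conditions hold, then $Y$ kills $V_1^{k_1}\cdots V_s^{k_s}P_sx$ whenever some $k_i>0$.*

*Proof.* Precomposing $\operatorname{Tr}$ with the rank-two transfer in two adjacent variables multiplies it by 3. So $Y$ is unchanged by each such transfer. The first assertion now follows from (4), and it covers the case $k_1>0$.

Suppose $k_1=0$ and $k_2$ is odd. Apply the transfer in the second and third variables. By (4), the result is a sum of elements as in (β). Every remaining case is covered by (γ). ∎

If $Y$ is invariant and kills $tR^2N'$, then (1) shows that $y(w)=Y(Pw)$ is an invariant functional on $RN'$. We use this in both of the following sections.

## 5. Proof of Theorem C

We recall Singer's complex [S]. Put $e_s=V_1\cdots V_s$ and $v_i=V_i/e_{i-1}$. Let $\Gamma_s\subset\mathcal D_s[e_s^{-1}]$ be spanned by the Dickson monomials $\gamma$ in which the exponent of $e_s$ is at least $-|\gamma|$. The groups $\Gamma_s(N)=\Gamma_s\otimes N$, with differential
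$$\partial(v_1^{j_1}\cdots v_s^{j_s}\otimes x)=v_1^{j_1}\cdots v_{s-1}^{j_{s-1}}\otimes Sq^{j_s+1}x,$$
compute $\operatorname{Tor}_*(N)$. The comparison with the bar complex sends $v_1^{j_1}\cdots v_s^{j_s}\otimes x$ to $[Sq^{j_1+1}|\cdots|Sq^{j_s+1}]x$, or to zero if some $j_i<0$.

By [H2] for $N=\mathbb F$, and [HT] in general, $\ell_s(\omega P_sx)$ is represented by $\omega e_s^{|x|}\otimes x$. In particular, with $n=|x|$,
$$\ell_1(t^kPx)=[Sq^{n+k+1}]x,\qquad \ell_s(P_sx)=[Sq^{2^{s-1}n+1}|\cdots|Sq^{2n+1}|Sq^{n+1}]x.\tag{7}$$

**Lemma 8.** *For unstable $N$ and $1\le k\le s$, there is a map $\tau:\operatorname{Tor}_k(R^{s-k}N)\to\operatorname{Tor}_s(N)$ such that $\tau\ell_k=\ell_s\operatorname{Tr}$ on $R_kR^{s-k}N$.*

*Proof.* Identify $\gamma\otimes x$ with the $N$-valued rational function $\gamma e_s^{-|x|}P_sx$. The degree $d$ part of $\Gamma_s(N)$ becomes the degree $d$ part of $e_s^{-d}R_sN$, and $\ell_s$ is represented by inclusion. We have
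$$e_s^{-|x|}P_sx=\sum_iv_s^{-i}\,e_{s-1}^{-|x|-i}P_{s-1}Sq^ix.$$
The function $v_s$ vanishes at $t_s=0$ and satisfies $\partial v_s/\partial t_s=1$. Hence the differential is the residue at $t_s=0$.

Put $M=R^{s-k}N$. Elements of $\Gamma_k(M)$ are invariant under the stabilizer $\Pi$ of the partial flag $U_k\subset\cdots\subset U_s$. Their poles lie along linear forms in $U_k$. Let $\tau$ be summation over $GL_s/\Pi$. Since $e_k$ divides $e_s$, it maps $\Gamma_k(M)$ into $\Gamma_s(N)$.

We check that $\tau$ is a chain map for fixed $M$. Its summands are indexed by flags $W_k\subset\cdots\subset W_s$. Only those with $t_s\in W_k$ can have a residue at $t_s=0$. Intersection with $U_{s-1}$ identifies these flags with the ones that index $\tau$ on $\Gamma_{k-1}(M)$. For each of them, choose a coset representative that sends $t_k$ to $t_s$ and the other variables to a basis of $U_{s-1}$. This gives $\partial\tau=\tau\partial$ term by term.

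Finally, $\tau=\operatorname{Tr}$ on $R_kM$, because $[\Pi:B]$ is odd. ∎

**The value on $P_sx$.** We prove for all $s\ge2$ that
$$\ell_s(P_sx)=[Sq^1|\cdots|Sq^1]x^{2^s}.\tag{8}$$
We may assume $n=|x|>0$. Put
$$a_i=Sq^{2^in+1},\qquad b_i=Sq^{2^{s-1}n}\cdots Sq^{2^in},\qquad b_s=1.$$
The Adem relations $Sq^{2c+1}Sq^{c+1}=0$ and $Sq^{2c}Sq^{c+1}=Sq^{2c+1}Sq^c$ give $a_{i+1}a_i=0$ and $Sq^1b_i=b_{i+1}a_i$. Also $a_0x=0$. By (7), the two sides of (8) therefore differ by the boundary of
$$\sum_{i=0}^{s-1}[\underbrace{Sq^1|\cdots|Sq^1}_{s-i}|\,b_i\,|a_{i-1}|\cdots|a_0]\,x .$$

**The vanishing statement.** Let $s\ge3$, let $a$ be a functional on $\operatorname{Tor}_s(N)$, and put $Y=a\ell_s\operatorname{Tr}$. By Lemma 8 and (7), we have $Y=Y_E$, where $E$ is the extension of $RN'=R^{s-1}N$ classified by $a\tau$. We verify the conditions of §4.

Proposition 4 gives (α). Proposition 6 with $L=vN'$ and $J=N'$ gives (β); its condition on squares holds by (2).

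For (γ), put $w=v^kPx$. By (2), every iterated square of $w$ is a $Sq^1$-boundary. If $i=1$ and $k$ is even, then $Y(Pw)e=Sq^1(w^2)=0$ in $E$. If $i\ge2$, then $\ell_i(P_iw)=0$ by (8), and Lemma 8 applies.

Lemma 7 now gives $a\ell_s(\omega P_sx)=0$ for $|\omega|>0$. Since $a$ was arbitrary, $\ell_s(\omega P_sx)=0$.

**The counterexample to (H′).** Let $N$ be the quotient of $F(1)$ with basis $x,x^2,x^4,x^8$. By (8), $\ell_3(P_3x)$ is the image of the nonzero class of degree 11 in $\operatorname{Tor}_3(\mathbb Fx^8)$. The groups $\operatorname{Ext}_A^{4}(\mathbb F,\mathbb F)$ vanish in stems $6,5,3$. Hence $\operatorname{Tor}_4(N/\mathbb Fx^8)$ vanishes in degree 11, and $\ell_3(P_3x)\ne0$. ∎

## 6. Proof of Theorem A

### 6.1. Standard facts

**Homology of $QX$** [CLM]. The algebra $H_*QX$ is polynomial on certain classes $Q^Ix$, of weight $2^{\operatorname{length}I}$. They are primitive modulo terms of higher total weight. Since $h(f)$ is primitive, its leading weight is a power $2^s$, and its leading term is a sum of classes $Q^Ix$ (squares included). This term therefore comes from the diagonal $BV_+\wedge X\to D_{2^s}X$, where $V=(\mathbb Z/2)^s$ acts regularly.

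**Cohomology of $D_2X$.** This is spanned by the classes $u^kPa$ and the transfers $\operatorname{tr}(a\otimes b)$. The kernel of $\operatorname{tr}$ consists of the symmetric tensors, and $u$ kills transfers. The quotient by transfers is $R\tilde H^*X$, and the submodule $u\tilde H^*D_2X$ is $uR\tilde H^*X$. The operation $P$ is multiplicative, and
$$P(a+b)=Pa+Pb+\operatorname{tr}(a\otimes b).$$
Formula (1) holds, except that for $k=0$ it has the extra term
$$\sum_{2i<r}\operatorname{tr}(Sq^ia\otimes Sq^{r-i}a).\tag{9}$$
The operation $P$ is also defined on integral classes of even degree, and it takes torsion classes to torsion classes.

**James–Hopf invariants.** Let $j_r:\pi_n^sX\to\pi_n^sD_rX$ be the James–Hopf homomorphism. In the configuration model of $QX$, it is the transfer sum over $r$-element subsets, and $h_1(j_rf)=h_r(f)$ [K1, AE]. We use three standard properties and recall why they hold.

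**(J1)** *If $h_q(f)=0$ for $q<2r$, then $h_k(j_2f)=0$ for $k<r$, and $h_r(j_2f)$ is the transfer of $h_{2r}(f)$.*

Sort the sets of $k$ pairs of points by the size $q\le2k$ of their union. This writes $j_kj_2f$ as a sum of images of the $j_qf$ under stable maps. The map for $q=2k$ is the transfer. It is injective in homology, since the index is odd.

**(J2)** *If $h_1(g)=0$ and $E$ is the cohomology of the stable cone of $g$, then $\langle h_2(g),t^kPw\rangle=Y_E(t^kPw)$.*

After suspending, we may take $k=0$. Put $d=|w|$, and lift $w$ to the fibre $G$ of $Sq^{d+1}:\Sigma^dH\mathbb F\to\Sigma^{2d+1}H\mathbb F$. Then $\Omega^\infty G\simeq K(\mathbb F,d)\times K(\mathbb F,2d)$, and $\iota_{2d}$ has reduced coproduct $\iota_d\otimes\iota_d$. The pullback of $\iota_{2d}$ to $QX$ takes the value $Y_E(Pw)$ on $h(g)$, and it differs from $Pw$ by a primitive. In the universal case $X=K(\mathbb F,d)$, primitives of degree $2d$ have weight one. So the difference vanishes on $h(g)$.

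**(J3)** *As $\mathbb Z/2$-equivariant stable maps $S^n\to X\wedge X$,*
$$(g\wedge g)\Delta=\Delta g+\operatorname{tr}\circ j_2g .$$

The left side is the transfer sum over ordered pairs of points. The two terms on the right come from the diagonal and the off-diagonal pairs; compare [CR].

Now let $g\in\pi_{2m}^sX$ with $m$ even and $h_1(g)=0$. Suppose $w\in H^mX$ and $w^2$ is the reduction of an integral class $c$. Since $Sq^{m+1}w=Sq^1(w^2)$ in the cone, (J2) gives
$$\langle h_2(g),Pw\rangle\equiv\tfrac12\langle c,g\rangle\pmod 2.\tag{10}$$

### 6.2. The functional $Y$

Let $f$ have leading weight $2^s\ge4$, and put $g_i=j_2^if\in\pi_n^s(D_2^iX)$. By (J1), $g_i$ has leading weight $2^{s-i}$. The class $Y=h_1(g_s)=h_2(g_{s-1})$ is the transfer of $h_{2^s}(f)$ to the Sylow 2-subgroup of $\Sigma_{2^s}$. It is nonzero, and it is an invariant functional because it is a stable Hurewicz image.

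We claim that $Y$ factors through the diagonal restriction $\tilde H^*D_2^sX\to R^s\tilde H^*X$ and satisfies $Y=Y\circ\operatorname{Tr}$. This is a double coset calculation, as in [K2].

Lift $h_{2^s}(f)$ to $z\in\tilde H_n(BV_+\wedge X)$. The cosets of the Sylow subgroup are the complete binary trees with leaf set $V$. Nontrivial $V$-orbits contribute nothing, since transfers to proper subgroups of $V$ vanish. The fixed trees correspond to the complete flags in $V$. So $Y$ is diagonal restriction, followed by $\operatorname{Tr}$, followed by $z$. This proves the claim.

For the rest of the proof put
$$X'=D_2^{s-2}X,\qquad H=\tilde H^*X',\qquad g=g_{s-2}.$$
Then $h_1(g)=h_2(g)=0$. We also regard $Y$ as a functional on $R^2H$, through the surjection $H\to R^{s-2}\tilde H^*X$.

**Condition (α).** Restrict the cone extension of $j_2g$ to $uRH$. By (J2) and Proposition 4, $Y$ satisfies (α). By Lemma 7, $Y$ kills $tR^2H$. Hence $n=2m$ is even, and $Y$ is the square of the class $y\in H_mD_2X'$ given by $y(w)=Y(Pw)$. Pushing forward to $D_{2^s}X$ shows that $h_{2^s}(f)$ is a square.

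**Condition (γ).** The element in (γ) is $Pw$, where $w=P_{i-1}(v^kPx)$ has even degree. By (2), $w^2=P_{i-1}(Sq^1b)$ for some $b$. This is the reduction of an integral torsion class. So $Y(Pw)=0$, by (10) applied to $j_2g$.

### 6.3. Condition (β)

The difficulty here is that the cone extension need not descend from $\tilde H^*D_2X'$ to $RH$. We construct a substitute. We may assume that $m$ is odd, and we treat two cases together.

* If $s\ge3$, put $\hat H=H$. Let $v$ be the degree-one operator that comes from the outer copy of $D_2$ in $X'$.
* If $s=2$ and $X=\mathbb RP^\infty$, put $\hat H=H^*X=\mathbb F[v]$.

Let $L=v\hat H$. Let $J\subset H$ be the submodule spanned by $vz^2$ and $v^2z^2$ for $z\in\hat H$. Then $(vz)^2=Sq^1(vz^2)$, as Proposition 6 requires.

Let $\mu$ be the cup product, and define the unstable module
$$W=\operatorname{coker}\big((\mu,\operatorname{tr}):\operatorname{Sym}^2H\to H\oplus\tilde H^*D_2X'\big).$$
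In $W$ we have $\operatorname{tr}(a\otimes b)=ab$ and $a^2=0$ for $a,b\in H$.

*The cone extension of $(g,j_2g)$ descends to $W$.* Let $T(X')$ be the fibre of $1-\text{swap}$ on $\Sigma^\infty X'\wedge X'$. It receives a map from the homotopy fixed points of the swap. Since $n\ge2$, we have $\pi_nT(S^n)=0$. By (J3), the composite
$$S^n\xrightarrow{(g,\,j_2g)}\Sigma^\infty(X'\vee D_2X')\xrightarrow{(\Delta,\,\operatorname{tr})}T(X')$$
is null, so the second map extends over the cone.

The map $H\otimes H\to H^*T(X')$ factors through $\operatorname{Sym}^2H$. Thus $(\mu,\operatorname{tr})$ lifts $A$-linearly to the cohomology of the cone. The image of the lift does not contain $e$, because $\operatorname{tr}$ is injective on $\operatorname{Sym}^2H$ in odd degrees. Dividing by this image gives an extension $E_W$ of $W$.

*A twisted map into $W$.* On the submodule $RJ+uRH$ of $RH$, define $\sigma$ with values in $W$ by
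$$\sigma(uPa)=uPa+va^2,\qquad \sigma(u^kPa)=u^kPa\quad(k\ne1).$$
We check that $\sigma$ is well defined and $A$-linear.

In $W$ we have $Sq^{2j}(va^2)=v(Sq^ja)^2$ and $Sq^{2j+1}(va^2)=(vSq^ja)^2=0$. By (1), $\sigma$ is therefore $A$-linear on $uRH$.

A product of two elements of $J$ of the same parity is a square in $H$. Hence $Pa\in W$ is additive in $a\in J$, and the term (9) vanishes in $W$ for $a\in J$ and $r$ even.

Now let $r=2j+1$. If $a\in J$ has even degree, all odd Steenrod squares kill it, so (9) vanishes. If $a=vz^2$, then (9) equals
$$\sum_{i+i'=j}v^3(Sq^iz\cdot Sq^{i'}z)^2=\begin{cases}v(Sq^ja)^2&j\text{ even},\\0&j\text{ odd}.\end{cases}$$
In all cases (9) equals $(|a|-j)\,v(Sq^ja)^2$. This is exactly what $\sigma$ adds to the term $(|a|-j)\,uPSq^ja$ of (1). So $\sigma$ is $A$-linear.

*Conclusion.* Let $E$ be the restriction of $\sigma^*E_W$ to $uRH$. Assumption 2 of Proposition 6 holds by construction. The correction terms $va^2$ lie in $H$. They do not affect $Y_E$, by (J2) and $h_2(g)=0$. Hence $Y_E$ agrees with $Y$ on $R(uRH)$, and assumption 1 holds.

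Proposition 6 gives $y(RL)=0$. For $s\ge3$ this is (β).

### 6.4. End of the proof

For $s=2$, case 1 of the theorem was proved in §6.2. For $s\ge3$, Lemma 7 shows that $Y$ is supported on the classes $P_sx$. Define $\xi\in\tilde H_*X$ by $\langle\xi,x\rangle=Y(P_sx)$. Then $Y$ is the iterated square of $\xi$, and pushing forward gives $h_{2^s}(f)=\xi^{2^s}$.

For the exclusions, let $s\geq2$ and suppose that $x^2$ lifts to an integral class $c$. By (10),
$$Y(P_sx)\equiv\tfrac12\langle P_{s-1}c,\,g_{s-1}\rangle\pmod 2.$$
This vanishes if $c=0$ or if $f$ has finite order. That excludes case 2 in each of the stated situations. (For $\mathbb RP^\infty$, squares lift and the stable homotopy groups are finite.) Together with (γ), it also excludes case 1 when $m$ is even.

It remains to exclude case 1 when $m$ is odd. If squares vanish, apply Proposition 6 to the cone extension of $j_2f$, with $L=H$ and $J=0$. If $X=\mathbb RP^\infty$, apply §6.3, where $L=H$. In both cases $y=0$, a contradiction.

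Finally, leading weight 1 means detection by homology. Leading weight 2 implies detection by a Steenrod square in the cone, by (J2). This gives the assertions about (E). ∎

## 7. Proof of Theorem B

We have $H^*BSO(3)=\mathbb F[w_2,w_3]$, with
$$Sq\,w_2=w_2+w_3+w_2^2,\qquad Sq\,w_3=w_3(1+w_2+w_3).$$
Through internal degree 10, a minimal free resolution $F_*$ of $\tilde H^*BSO(3)$ begins as follows. Subscripts on generators are degrees.

| | generators and their images |
|---|---|
| $F_0$ | $a_2\mapsto w_2,\quad a_6\mapsto w_2^3$ |
| $F_1$ | $b_5\mapsto Sq^3a_2,\quad b_6\mapsto Sq^4a_2,\quad b_9\mapsto Sq^2Sq^1a_6+Sq^4Sq^2Sq^1a_2,\quad b_{10}\mapsto Sq^8a_2$ |
| $F_2$ | $c_6\mapsto Sq^1b_5,\quad c_{10}\mapsto Sq^5b_5$ |

To check this, note that $F_0$ maps onto the cohomology in this range. Its kernel has dimensions $1,1,2,2,4,4$ in degrees $5,\dots,10$. By the Adem relations, bases of the kernel in these degrees are the images of
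$$b_5;\qquad b_6;\qquad Sq^2b_5,\ Sq^1b_6;\qquad Sq^3b_5,\ Sq^2b_6;$$
$$Sq^4b_5,\ Sq^3b_6,\ Sq^2Sq^1b_6,\ b_9;\qquad Sq^4b_6,\ Sq^3Sq^1b_6,\ Sq^1b_9,\ b_{10}.$$
The kernel in $F_1$ then has dimensions $0,1,0,1,1,2$. It is spanned by $A\,Sq^1b_5$ and $Sq^5b_5$. The kernel in $F_2$ is $A\,Sq^1c_6$ in this range.

By minimality and induction, each $F_k$ with $k\ge3$ has just one generator of degree at most $k+7$, and it has degree $k+4$. So the Adams $E_2$-term vanishes in stem 7. The class dual to $c_{10}$ is therefore a permanent cycle. Let $f\in\pi_8^sBSO(3)$ be an element of Adams filtration at least 2 that it represents.

The integral class $p_1^2$ reduces to $w_2^4$. Compare $F_*$ with the periodic resolution of $H^*H\mathbb Z=A/ASq^1$. Since $Sq^1Sq^4Sq^2=Sq^4Sq^3$, the comparison map sends the first three generators to
$$Sq^4Sq^2a_2,\qquad Sq^4b_5,\qquad c_{10}.$$
Thus $p_1^2\circ f$ is detected by $h_0^2$ in the Adams spectral sequence of $\Sigma^8H\mathbb Z$. In other words,
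$$\langle p_1^2,f\rangle\equiv4\pmod8.$$

Since $f$ has filtration at least 2, it is zero in mod 2 homology and its cone extension splits. So no primary operation detects it, and $h_q(f)=0$ for $q<4$ by §6.1. Evaluating (J3) on $p_1\otimes p_1$ gives
$$2\langle Pp_1,j_2f\rangle=-\langle p_1^2,f\rangle,$$
so $\langle Pp_1,j_2f\rangle\equiv2\pmod4$. The class $Pp_1$ reduces to $(Pw_2)^2$. Hence $h_2(j_2f)\ne0$ by (10), and $h_4(f)\ne0$ by (J1).

For $MO(2)$, compose $f$ with the Becker–Gottlieb transfer of $BO(2)\to BSO(3)$, and then with the collapse $BO(2)\to BO(2)/BO(1)\simeq MO(2)$. The resulting element $f'$ has filtration at least 2.

Let $c\in\tilde H^4(MO(2);\mathbb Z)$ be the pullback of the Thom class of the complexified universal bundle. It reduces to the square of the mod 2 Thom class. On $BO(2)$ it agrees rationally with $-p_1$. The fibre $\mathbb RP^2$ has Euler characteristic 1, so $\langle c^2,f'\rangle=\langle p_1^2,f\rangle$. The same argument gives $h_4(f')\ne0$ in $H_8D_4MO(2)=\mathbb F$. This class is the parity of the number of quadruple points. ∎
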